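\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\fix}{\operatorname{fix}}
\newcommand{\rk}{\operatorname{rank}}

\begin{document}
\title[Cutoff for Random Shuffles]{Almost Ramanujan Cayley Graphs and Cutoff for Random Shuffles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Abstract}

We study the random walk on the symmetric group driven by $k$ independent, uniformly chosen fixed-point-free involutions of $[n]=\{1,\ldots,n\}$. For every $\epsilon>0$ and every fixed $k\geq k_0(\epsilon)$, we prove that with high probability all nontrivial eigenvalues of the Cayley graph have modulus at most $k^{1/2+\epsilon}$. The exponent $1/2$ is optimal. It follows that the mixing time is within a factor $1+O(\epsilon)$ of the counting bound $\log n!/\log k$, and that there is cutoff when $k$ tends to infinity slowly. The main step compares the chain with a slightly perturbed copy of itself.

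\section{Introduction}

Diaconis and Wood \cite{DW} and Smith \cite{Smith} asked whether a typical Markov chain has cutoff. They studied random birth and death chains, for which the answer can be read off from the spectral gap and the mixing time \cite{DLP}. The question originates with random walks on groups, where it goes back to Aldous and Diaconis. Results of \cite{DH,Wil,HO} treat large families of groups, and Zhu \cite{Zhu} recently proved cutoff on every finite group $G$ when the number of random generators is at least a constant multiple of $\log|G|$ and at most $|G|^{o(1)}$. For card shuffling this requires about $n\log n$ generators. This paper treats a number of generators that does not grow with $n$.

Let $n$ be even, and let $s_1,\ldots,s_k$ be independent uniform fixed-point-free involutions in $S_n$. This is the usual perfect matching model of a random $k$-regular graph, but we study its Cayley graph. Put $A=s_1+\cdots+s_k$. An event holds \textit{with high probability} if its probability tends to $1$ as $n\to\infty$.

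\begin{thm}[Almost Ramanujan Cayley Graphs]\label{Main}
For every $\epsilon>0$ there is $k_0$ such that, for each fixed $k\geq k_0$, with high probability
\[
\|\rho(A)\|\leq k^{1/2+\epsilon}
\]
for every irreducible representation $\rho$ of $S_n$ of dimension greater than $1$.
\end{thm}

The Alon--Boppana bound $2\sqrt{k-1}-o(1)$ shows that the exponent cannot be lowered. When $4\mid n$, the kernel $A/k$ defines a walk on the alternating group. Write $\tau_n(\xi)$ for the first time at which its total variation distance from uniform is below $\xi$. There is \textit{cutoff} if $\tau_n(\xi)/\tau_n(1-\xi)\to1$ for all $0<\xi<1$.

\begin{cor}[Cutoff for Random Shuffles]\label{Cutoff}
Let $4\mid n$. For $0<\epsilon<1/2$, fixed $k\geq k_0(\epsilon)$ and $0<\xi<1$, with high probability
\[
(1-o(1))\frac{\log n!}{\log k}\leq\tau_n(\xi)\leq\frac{1+o(1)}{1-2\epsilon}\,\frac{\log n!}{\log k}.
\]
There is also a sequence $k^*(n)\to\infty$ such that, whenever $k(n)\to\infty$ and $k(n)\leq k^*(n)$, the walk has cutoff at time $\log n!/\log k(n)$ with high probability.
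\end{cor}

We do not prove exact cutoff for a fixed $k$, and we do not treat generators that are uniform on all of $S_n$. Section \ref{SecCompare} shows where the involution hypothesis enters.

Kassabov \cite{Kas} constructed bounded-degree expander Cayley graphs of $S_n$, and \cite{JMRW} converts these into almost Ramanujan graphs with specially designed generators. Random Cayley graphs of simple groups of Lie type of bounded rank are expanders \cite{BGGT}. For a bounded number of random permutations, polynomial bounds on the diameter and mixing time appear in \cite{HSZ,EJ}. Near-optimal eigenvalue bounds are known for their action on $r$-tuples when $r$ is fixed \cite{BC,CGTV}, and when $r\leq n^{1/20-\epsilon}$ by work of Cassidy \cite{Cas}. The Cayley graph is the case $r=n$.

The idea of the proof is as follows. If a small set has an eigenvalue above $k^{1/2+\epsilon}$, then in a suitable average its points keep more than $\sqrt k$ of their edges inside it. Two sets of more than $\sqrt k$ letters tend to intersect. So if the generators and a small perturbation of them both have such a set, the two chains can follow many common words without leaving these sets. Their relative position records the words, which forces the sets to be large.

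Sections \ref{SecWords} to \ref{SecTraces} contain the tools and treat small representations. Section \ref{SecCompare} carries out the comparison, Section \ref{SecAmplify} strengthens its conclusion, and Section \ref{SecEnd} finishes the proof. We use the trajectory method of \cite{BS,FJRST,Eb}, and we bound the number of large eigenvalues before excluding them, as in \cite{SX}.

We now fix notation. From here on $0<\epsilon<1/100$ is fixed, $k$ is large in terms of $\epsilon$, and $n$ is large in terms of $k$. Positive constants $c,C$ depend only on $\epsilon$, while $O(\cdot)$ and $o(\cdot)$ may depend on $k$. We prove Theorem \ref{Main} with $6\epsilon$ in place of $\epsilon$.

A \textit{word} is a sequence of \textit{letters} from $[k]$. It acts by applying the corresponding $s_i$ in order, and it is \textit{reduced} if consecutive letters differ. The number of fixed points of a permutation $w$ is $\fix(w)$. Let $X_r$ be the set of $r$-tuples of distinct points of $[n]$. The indices of a tuple $x$ are called \textit{labels}, and $[x]$ is the set of its entries. For a set $F$ of tuples, $\|A\|_F$ is the norm of the matrix of $A$ restricted to $F$. The ball of radius $t$ about $x$ has at most $k^{t+1}$ points. If $\|A\|_F\leq\Lambda$ for this ball, then at most $\Lambda^t$ words of length $t$ send $x$ to any given point.

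\section{Fixed Points of Words}\label{SecWords}

\begin{lemma}[Words with Constants]\label{Words}
Let $g_1,g_2,\ldots$ be independent uniform permutations, and let $v=u_mg_{i_m}^{e_m}\cdots u_1g_{i_1}^{e_1}$, where $m\geq1$, $e_j=\pm1$ and the $u_j$ are deterministic. Suppose that $\fix(u_j)\leq f$ whenever $u_j$ stands between two mutually inverse symbols. Then for all integers $r\geq1$ and all $y>0$,
\[
P[\fix(v)\geq y]\leq\big(Cm(rm+f)/y\big)^r.
\]
\end{lemma}

We may assume $rm\leq n/4$. Choose $r$ independent uniform points, and follow their trajectories one after another, revealing values of the $g_i$ as needed. Let $B$ be the set of points met so far, so $|B|\leq3rm$. Call a trajectory free if it starts outside $B$ and each newly revealed point $z$, at step $j$, satisfies $z\notin B$ and $u_jz\notin B$, and also $u_jz\neq z$ if $u_j$ stands between inverse symbols.

Every step of a free trajectory reveals a new value, and it does not end at its starting point. Given the earlier trajectories, the chance of not being free is at most $Cm(rm+f)/n$. Thus $E(\fix(v)/n)^r\leq(Cm(rm+f)/n)^r$, and Markov's inequality applies. $\square$

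Write $s_i=g_i\iota g_i^{-1}$ for a fixed involution $\iota$ without fixed points. Taking $f=0$ and $r=\lceil\log^2n\rceil$, a union bound shows that with high probability
\begin{equation}\label{Short}
\fix(w)\leq\log^7n\quad\text{for all nonempty reduced $w$ of length at most }\log^2n.
\end{equation}

We also need a statement about much longer words. Suppose some disjoint sets of letters, each of size at least two, have been designated as \textit{classes} $1,\ldots,J$. A \textit{move} of class $j$ is a word consisting of two distinct letters of that class. Given a sequence $\omega$ of classes, an \textit{$\omega$-word} is a sequence of moves whose $i$th move has class $\omega_i$.

\begin{lemma}[Long Patterns]\label{Pattern}
For $\gamma>0$ there are $J=J(\gamma)$ and a sequence $\omega=\omega(n)$ in $[J]$, with consecutive terms distinct, for which the following holds with high probability. For every choice of classes and every $\ell\leq n$, two distinct $\omega$-words of $\ell$ moves agree at no more than $n^{4\gamma}\ell$ points.
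\end{lemma}

Let $L=\lceil n^\gamma\rceil$ and $J=\lceil1/\gamma\rceil+1$. Put $\omega^1=(1)$, and let $\omega^j$ consist of $L$ repetitions of $(\omega^{j-1},j)$. Its length lies between $L^{j-1}$ and $3L^{j-1}$. Take $\omega=\omega^J$.

Fix the classes, for which there are $O(1)$ choices. We claim that full-length $\omega^j$-words, and quotients of two distinct ones, have at most $f_j=O(L^{j+1})$ fixed points. For $j=1$ this follows from \eqref{Short}.

For the inductive step, conjugate the letters of class $j$ by an independent uniform $g$, which preserves the law. An $\omega^j$-word has $2L$ factors, alternately $\omega^{j-1}$-words and moves of class $j$. To compare two such words, discard their common initial and final factors. Up to conjugacy, the quotient is then either a quotient of two distinct factors, or a word with at most $4L$ symbols $g^{\pm1}$ whose constants all have at most $f_{j-1}$ fixed points. A single word also has the latter form.

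Apply Lemma \ref{Words} with $r=L^{j-1}$ and $y$ a large multiple of $L^{j+1}$. The bound beats the number $k^{12L^{j-1}}$ of pairs of words, proving the claim. Finally, if $L^{j-2}<\ell\leq L^{j-1}$, extend two words of $\ell$ moves by the same moves and use $f_j=O(L^3\ell)$. $\square$

\section{Cores}\label{SecCores}

In this section the letters act as involutions on some set, and $J$ is bounded in terms of $\epsilon$. Given a partition of $[k]$ into $J$ classes, a \textit{$D$-core} is a nonempty set $\Omega$ such that, for each $z\in\Omega$ and each class, at least $D$ moves of that class send $z$ into $\Omega$.

\begin{lemma}[Existence of Cores]\label{Core}
Suppose each point of $U$ is sent into $W$ by at least $d$ letters of every class, and $d|U|\geq2J|W|$. Then $U$ contains a $D$-core with $D=d^2|U|/(4J|W|)$.
\end{lemma}

Repeatedly delete a point for which, in some class, fewer than $D$ moves lead to remaining points. If everything is deleted, one class accounts for a set $U_1$ of at least $|U|/J$ deletions. Count pairs consisting of a point of $U_1$ and a move of this class that sends it into $U_1$. Since moves can be reversed, the order of deletion shows that there are fewer than $2D|U_1|$ pairs.

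On the other hand, $e\geq d|U_1|\geq2|W|$ edges of this class join $U_1$ to $W$. By Cauchy--Schwarz, the number of pairs is at least $e^2/|W|-e\geq e^2/(2|W|)\geq2D|U_1|$. This is a contradiction. $\square$

\begin{lemma}[Splitting the Letters]\label{Split}
Let $\Sigma$ be a random subset of $[k]$ with mean size $m\geq k^\epsilon$. There are a partition into $J$ classes and a number $d\geq m/(4J)$ such that
\[
d\,P[\Sigma\text{ has at least $d$ letters of every class}]\geq m/\log^2k.
\]
\end{lemma}

Dyadic decomposition gives $d'\geq m/2$ with $d'P[|\Sigma|\geq d']\geq m/(C\log k)$. Put $d=d'/(2J)$. A uniformly random partition gives a set of size at least $d'$ at least $d$ letters of every class with probability at least $1/2$. Average over the partition. $\square$

A \textit{$(d_1,d_2)$-frame} is a pair of nonempty sets $(U,W)$ such that each point of $U$ is sent into $W$ by at least $d_1$ letters, and each point of $W$ is sent into $U$ by at least $d_2$ letters.

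\begin{lemma}[Eigenvalues Give Cores]\label{Frame}
Let $F$ be a set of tuples with $\|A\|_F\geq\lambda\geq k^{1/2+\epsilon}$. Then $F$ contains a frame with $d_1d_2\geq\lambda^2/(C\log^2k)$. For some partition into $J$ classes, it also contains a $(\lambda^2/\log^5k)$-core.
\end{lemma}

By \cite[Lemma 3.3]{BL}, a loopless multigraph of maximum degree at most $k$ has spectral radius at most $C\log k$ times the maximum of $e(U,W)/\sqrt{|U||W|}$ over disjoint vertex sets. Take a maximizing pair, with $e$ edges between them, and set $d_1=e/(2|U|)$ and $d_2=e/(2|W|)$. Repeatedly deleting points of smaller degree removes fewer than $e$ edges, so a frame remains.

Since $d_1,d_2\leq k$, both are at least $k^\epsilon$. Apply Lemma \ref{Split} to the set of letters that send a uniform point of $U$ into $W$. It gives $d\geq d_1/(4J)$ and a set $U_0\subset U$, whose points have at least $d$ such letters in every class, with $d|U_0|\geq d_2|W|/\log^2k$. Now use Lemma \ref{Core}. $\square$

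\section{From Traces to Norms}\label{SecTraces}

Let $\chi$ and $d_\rho$ be the character and dimension of an irreducible representation $\rho$. We use two known estimates. First, by \cite[Theorem 1.1]{LiS}, for each fixed $a>0$ the sum of $d_\rho^{-a}$ over representations with $d_\rho>1$ tends to $0$. Second, by \cite[Theorem 1.3]{LaS}, uniformly in $\rho$ and $w$,
\begin{equation}\label{LS}
|\chi(w)|\leq d_\rho^{\,1-\frac{\log(n/f)}{2\log n}+o(1)},\qquad f=\max(\fix(w),1).
\end{equation}
This has the following consequence:
\begin{equation}\label{LS2}
|\chi(w)|\leq d_\rho^{5/6}\qquad\text{if }\fix(w)\leq\frac{\log d_\rho}{2\log n}.
\end{equation}
Indeed, put $f=\fix(w)\leq n/2$ and restrict $\rho$ to the copy of $S_{n-f}$ containing $w$. The branching rule gives at most $n^f$ constituents. By \eqref{LS}, each has character at most the $2/3$ power of its dimension at $w$. H\"older's inequality gives $|\chi(w)|\leq n^{f/3}d_\rho^{2/3}$.

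\begin{lemma}[Removing Outliers]\label{Outliers}
Let $\mathcal R$ be a set of irreducible representations of dimension greater than $1$, and let $\Lambda\geq1$. Suppose that with high probability each $\rho\in\mathcal R$ admits an even $t\geq c\log d_\rho/\log k$ with
\begin{equation}\label{Trace}
\sum_{|w|=t}|\chi(w)|\leq3d_\rho\Lambda^t.
\end{equation}
Then with high probability $\|\rho(A)\|\leq k^{\epsilon/2}\Lambda$ for all $\rho\in\mathcal R$.
\end{lemma}

For $S\subset[k]$, let $A_S=\sum_{i\in S}s_i$, and let $N_S(\lambda)$ count the eigenvalues of $\rho(A_S)$ of modulus greater than $\lambda$. Say that $(\lambda,a)$ is admissible if, with high probability, $N_S(\lambda)\leq d_\rho^{1-a}$ for all $S$ and all $\rho\in\mathcal R$. By \eqref{Trace}, $(k^{\epsilon/4}\Lambda,c\epsilon/8)$ is admissible. We show that if $(\lambda,a)$ is admissible and $\lambda\geq1$, then so is $(10\lambda\log k,3a/2)$. After at most $C$ repetitions we have $a>1$, which proves the lemma.

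For disjoint $S',S''$, let $P',P''$ project onto the eigenvectors counted by $N_{S'}(\lambda)$ and $N_{S''}(\lambda)$. Conjugating the letters of $S''$ by an independent uniform permutation preserves the law. By Schur's lemma, the average of $\|P'P''\|_{HS}^2$ over this conjugation is $\rk P'\rk P''/d_\rho$. Markov's inequality and the bound on $\sum d_\rho^{-a/5}$ show that, with high probability,
\[
\|P'P''\|_{HS}^2\leq d_\rho^{1-9a/5}\quad\text{for all }S',S'',\rho.
\]
Then $P'+P''$ has at most $b=k^2d_\rho^{1-9a/5}$ eigenvalues above $1+1/k$.

For $\lambda\leq\mu\leq k$, write $\rho(A_{S'})$ as the sum of a matrix of norm at most $\lambda$, a matrix of rank $N_{S'}(\mu)$, and a matrix lying between $-\mu P'$ and $\mu P'$. Do the same for $S''$. Adding, we obtain
\[
N_{S'\cup S''}(\mu+3\lambda)\leq N_{S'}(\mu)+N_{S''}(\mu)+2b.
\]
This is trivial for $\mu>k$. Starting from single letters and merging sets over $\lceil\log_2k\rceil$ generations gives $N_S(10\lambda\log k)\leq2kb\leq d_\rho^{1-3a/2}$. $\square$

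As a first application, take $t=2\lfloor\log n/(20\log k)\rfloor$. At most $(2\sqrt k)^t$ words of this length reduce to the empty word. All others have $|\chi(w)|\leq d_\rho^{2/3}\leq d_\rho k^{-t}$, by \eqref{Short}, \eqref{LS} and $d_\rho\geq n-1$. So with high probability
\begin{equation}\label{Small}
\|\rho(A)\|\leq k^{1/2+\epsilon}\qquad\text{whenever }1<d_\rho\leq n^{12/\epsilon}.
\end{equation}

Put $\ell_0=2\lfloor\log n/(2\log k)\rfloor$ and $\Delta=n^{1-\epsilon/4}$.

\begin{lemma}[Equidistribution]\label{Equi}
Assume \eqref{Small}. Let $w$ be a random word of length $\ell_0$ that takes each value with probability at most $k^{-(1/2+2\epsilon)\ell_0}$. For $E,E'\subset[n]$ and $x,y\in X_r$, each of the events
\[
\Big||wE\cap E'|-\frac{|E||E'|}{n}\Big|>\Delta,\qquad\#\{p:wx_p=y_p\}>\Delta
\]
has probability at most $n^{-\epsilon/3}$.
\end{lemma}

Let $\Lambda=k^{1/2+\epsilon}$, and note that $n/k^2\leq k^{\ell_0}\leq n$. Let $f,f'$ be the centered indicators of $E,E'$. The tensor square of the standard representation has one trivial constituent, and \eqref{Small} covers the others. Summing over all words of length $\ell_0$,
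\[
\sum_w\langle wf,f'\rangle^2\leq\Big(\frac{k^{\ell_0}}{n-1}+\Lambda^{\ell_0}\Big)\|f\|^2\|f'\|^2\leq2n^2\Lambda^{\ell_0}.
\]
Similarly, $\sum_w\#\{p:wx_p=y_p\}\leq n(1+\Lambda^{\ell_0})$. Thus each event contains at most $2n^{\epsilon/2}\Lambda^{\ell_0}$ words, and has probability $O(n^{-\epsilon/2})$. $\square$

\begin{prop}[Short Tuples]\label{ShortTuples}
Fix $\delta>0$ depending only on $\epsilon$, and put $\kappa=\delta/50$. With high probability, for all $1\leq r\leq n^{1-\delta}$ and $t=2\lfloor\kappa r\log n/\log k\rfloor$,
\[
\sum_{|w|=t}(\fix(w)/n)^r\leq2k^{(1/2+\epsilon)t}.
\]
\end{prop}

The left side is the average over $x\in[n]^r$ of the number of words of length $t$ that fix $x$. Use Lemma \ref{Pattern} with $\gamma=\delta/10$ and $\ell=t+2$. Call a tuple exceptional if two distinct $\omega$-words of $\ell$ moves agree on it, for some choice of classes. Such tuples have density at most $k^{4\ell}n^{-\delta r/2}$. The tuples within distance $t$ of them have density at most $k^{-t}$, and so contribute at most $1$.

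For any other $x$, let $F$ be the ball of radius $t$ about $x$. If $\|A\|_F>k^{1/2+\epsilon}$, then $F$ contains a $k$-core by Lemma \ref{Frame}. From a point of this core, at least $k^\ell$ different $\omega$-words lead to distinct points of $F$. This is impossible since $|F|\leq k^{t+1}$. $\square$

\section{Expansion by Comparison to a Perturbed Chain}\label{SecCompare}

Put $\eta=\epsilon/200$, and fix a prime $q>4/\eta$ depending only on $\epsilon$.

\begin{thm}[Comparison]\label{Compare}
There is $c>0$ for which the following holds with high probability. If $r\leq n$ is a power of two and $M=n/r\leq n^{\eta/(10q)}$, then
\[
\|A\|_F\leq k^{1/2+3\epsilon}\qquad\text{for all }F\subset X_r\text{ with }|F|\leq n^{cnM^{-4q}}.
\]
\end{thm}

Write $Z=(s_1,\ldots,s_k)$, and take $J$ and $\omega$ from Lemma \ref{Pattern} with $\gamma=\eta/10$. Fix $r$. Let $\mathcal B$ be the event that \eqref{Short}, \eqref{Small} and the conclusion of Lemma \ref{Pattern} hold, but the theorem fails for this $r$. It suffices to prove $P[\mathcal B]=O(n^{-\epsilon/16})$.

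\medskip\noindent\textbf{Step 1: Types.}
For each $Z\in\mathcal B$, choose a frame $(U,W)$ inside an offending set, with $d_1d_2\geq k^{1+5\epsilon}$. For a point $x$ on either side, let $\Sigma(x)$ be the set of letters sending it to the other side. The \textit{type} of $Z$ consists of the laws of $\Sigma$ under the uniform measures on $U$ and on $W$, together with the ratio $|U|/|W|\in[1/k,k]$. Divide the types into $O(1)$ cells, within which the laws differ by at most $1/(10k)$ in total variation and the ratios by a factor at most $2$. Fix a nonempty cell, and let $\mathcal B_0\subset\mathcal B$ be the corresponding event.

Take one frame in this cell, and let $e_i$ count its edges with letter $i$. Because $s_i$ is an involution, $i$ belongs to $\Sigma(x)$ for exactly $e_i$ points on \textit{each} side. For independent uniform $x\in U$ and $y\in W$,
\[
E|\Sigma(x)\cap\Sigma(y)|=\frac{\sum_ie_i^2}{|U||W|}\geq\frac{(\sum_ie_i)^2}{k|U||W|}\geq\frac{d_1d_2}{k}\geq k^{5\epsilon}.
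\]
Lemma \ref{Split} gives a partition into $J+1$ classes and a number $d\in[k^{4\epsilon},k]$ such that this intersection has at least $d$ letters in every class with probability at least $k^{4\epsilon}/d$. We fix this partition.

Now let $Z,\tilde Z\in\mathcal B_0$ have frames $(U,W)$ and $(\tilde U,\tilde W)$. Let letter $i$ act on $X_r\times X_r$ by $(s_i,\tilde s_i)$. A letter of $\Sigma(x)\cap\Sigma(\tilde y)$ sends $(x,\tilde y)\in U\times\tilde W$ into $W\times\tilde U$, and these two products have sizes within a factor $2$. Lemma \ref{Core} therefore gives:
\begin{equation}\label{ProductCore}
\text{every subset of $U\times\tilde W$ of density $1-o(1)$ contains a $k^\epsilon$-core.}
\end{equation}

\medskip\noindent\textbf{Step 2: The perturbation.}
Choose $a$ with $n^{1-\eta}/q<q^a\leq n^{1-\eta}$. Let $H=\mathbb Z_q^a$ act regularly on a subset $B\subset[n]$, identified with $H$ by a uniform injection independent of $Z$. Each nonidentity element acts as a uniformly random product $\tau$ of $T=|B|/q$ disjoint $q$-cycles. Below, the cycles of $\tau$ are these $T$ sets.

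Let $Z^h$ be obtained by conjugating the letters of class $J+1$ by $h$. It has the law of $Z$ and is independent of the injection. Applying Cauchy--Schwarz to the proportion of $h\in H$ with $Z^h\in\mathcal B_0$ gives
\[
P[\mathcal B_0]^2\leq|B|^{-1}+P[Z\in\mathcal B_0,\ Z^\tau\in\mathcal B_0].
\]
We will show that the last probability is $O(n^{-\epsilon/8})$. Put $\tilde Z=Z^\tau$ and
\[
\alpha=M^{-q},\quad b=\lfloor T\alpha^2/2\rfloor,\quad b'=\lceil b/4\rceil,\quad\ell=\Big\lfloor\frac{b'\log n}{16\log k}\Big\rfloor.
\]
Then $\alpha^4\geq n^{-2\eta/5}$ and $en/b'\leq n^{2\eta}$. Outside an event of probability $O(n^{-\epsilon/8})$, the following hold whenever $Z,\tilde Z\in\mathcal B_0$. Words in (i) and (ii) are evaluated at $Z$.

\begin{enumerate}
\item[(i)] $|B\cap vB|\leq2|B|^2/n$ for every nonempty reduced word $v$ of length at most $\log^2n$.
\item[(ii)] If $u,u'$ are distinct $\omega$-words of $\ell$ moves, then $u'u^{-1}$ maps fewer than $b'$ cycles of $\tau$ onto cycles of $\tau$.
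\item[(iii)] For a proportion $1-o(1)$ of $(x,\tilde x)\in U\times\tilde W$, at least $b$ cycles of $\tau$ lie inside $[x]\cap[\tilde x]$.
\end{enumerate}

For (i), the mean is at most $|B|^2/n+\log^7n$ by \eqref{Short}. Azuma's inequality bounds the failure probability for each word by $\exp(-cn^{1-4\eta})$.

For (ii), the permutation $v=u'u^{-1}$ has at most $n^{1-\eta/2}$ fixed points by Lemma \ref{Pattern}. Reveal the cycles of $\tau$ in turn. Call one a success if it is $v$-invariant, or is the image of an earlier one under $v^{\pm1}$. An invariant cycle either consists of fixed points of $v$ or contains two distinct points $z,vz$. Since $q\eta>4$, each success has conditional probability at most $C/n$. Failure of (ii) requires $j=\lceil b'/2\rceil$ successes, which has probability at most $\binom Tj(C/n)^j\leq n^{-b'/3}$. There are at most $k^{4\ell}\leq n^{b'/4}$ pairs of words.

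For (iii), run the simple random walk on the frame $(U,W)$ for $\ell_0$ steps. Its word satisfies the hypothesis of Lemma \ref{Equi}. On either side, the uniform measure is at most $k$ times the stationary measure, which is proportional to degree. Hence independent uniform $x,x'\in U$ satisfy $\big||[x]\cap[x']|-r^2/n\big|\leq\Delta$ except with probability $O(n^{-\epsilon/3})$.

Put $\phi(I)=P_x[I\subset[x]]$. For a uniform set $I$ of size $j\leq2q$, it follows that
\[
E\phi(I)=M^{-j}+O(1/n),\qquad E\phi(I)^2=M^{-2j}+O(n^{-\epsilon/4}).
\]
By Markov's inequality, except with probability $O(n^{-\epsilon/8})$, the mean of $(\phi(I)-M^{-|I|})^2$ is at most $n^{-\epsilon/8}$, both over cycles of $\tau$ and over unions of two distinct cycles. The same holds for $\tilde W$, because $\tilde Z$ is also independent of $\tau$. Let $Y$ be the proportion of cycles inside $[x]\cap[\tilde x]$, for a uniform point of $U\times\tilde W$. Then
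\[
EY=\alpha^2+O(n^{-\epsilon/16}),\qquad EY^2=\alpha^4+O(n^{-\epsilon/16}).
\]
Chebyshev's inequality proves (iii).

It remains to derive a contradiction from (i)--(iii). By \eqref{ProductCore}, there is a $k^\epsilon$-core $\Omega\subset U\times\tilde W$ all of whose points have the property in (iii).

\medskip\noindent\textbf{Step 3: Recording a path.}
The \textit{relative position} of $(x,\tilde x)$ is the partial bijection $\pi$ of the labels given by $\pi(p)=p'$ when $x_p=\tilde x_{p'}$. Moves of classes $1,\ldots,J$ preserve it. A move $y$ of class $J+1$ changes it to the relative position of
\[
(x,\ y^{-1}\tau y\tau^{-1}\tilde x).
\]
The value $\pi(p)$ is unchanged unless $x_p\in B\cup y^{-1}B$. If a cycle of $\tau$ lies in $[x]\cap[\tilde x]$ and misses $y^{-1}B$, then the labels of $x$ on it form a cycle of $\pi^{-1}\pi'$, where $\pi'$ is the new relative position.

We construct a random path in $\Omega$ with $m=\lfloor c_1n\alpha^4/b\rfloor$ rounds, where $c_1$ is small in terms of $q$. We keep a set $Q$ of recorded labels, initially empty, which will have size at most $qmb$. Put $\ell_1=\lceil\log^{3/2}n\rceil$. A round consists of an $\omega$-word of $\ell$ moves, called its block, followed by one move of class $J+1$. All moves stay in $\Omega$, and each of the first $\ell-\ell_1$ is uniform among those available.

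We choose the last $\ell_1$ moves of the block so that, at its end,
\begin{equation}\label{Protect}
\#\{p\in Q:x_p\in y^{-1}B\}\leq b/16
\end{equation}
for $y$ the identity and for every move $y$ of class $J+1$. To see that this is possible, fix $y$ and consider any $n$ distinct candidates $u_1,\ldots,u_n$ for these moves. They are distinct reduced words, so by (i) the sets $B_i=u_i^{-1}y^{-1}B$ have pairwise intersections at most $2|B|^2/n$. For any set $E$ of size $|Q|$, Cauchy--Schwarz gives
\[
\frac1n\sum_i|E\cap B_i|\leq|B|\sqrt{3|Q|/n}\leq b/16,
\]
by the choice of $c_1$. So fewer than $n$ candidates fail for each $y$, while at least $k^{\epsilon\ell_1}>k^3n$ are available.

Choose an available move $y$ of class $J+1$. At least $b$ cycles of $\tau$ lie in $[x]\cap[\tilde x]$. At most $2|B|^2/n\leq b/4$ of them meet $y^{-1}B$, and at most $b/16$ carry a label of $Q$. Record $\lceil b/2\rceil$ of the others, add their labels to $Q$, and make the move $y$.

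A recorded cycle \textit{survives} if none of its labels is in $B\cup y^{-1}B$ just before the final move $y$ of any later round. Recorded cycles have disjoint label sets, so by \eqref{Protect} at most $mb/8$ fail to survive. Hence in at least $m/2$ rounds, at least $b'$ of the recorded cycles survive.

\medskip\noindent\textbf{Step 4: Reading the path.}
Fix a possible final relative position $\pi^*$. Condition on the history before a round, which starts at $(x,\tilde x)$ with relative position $\pi$. The cycles of $\pi^{-1}\pi^*$ determine, through $x$, a family of at most $n$ disjoint subsets of $[n]$. Call the round consistent if its block maps at least $b'$ members of this family onto cycles of $\tau$.

By (ii), a given set of $b'$ members is mapped in this way by at most one block. The conditional probability of consistency is therefore at most
\[
\binom n{b'}k^{-\epsilon(\ell-\ell_1)}\leq n^{2\eta b'-\epsilon b'/20}=n^{-\epsilon b'/25}.
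\]
If the path ends with relative position $\pi^*$, every round with $b'$ survivors is consistent. This has probability at most $2^mn^{-\epsilon b'm/50}$. There are at most $|U||\tilde W|$ possible final positions, so
\[
|U||\tilde W|\geq2^{-m}n^{\epsilon b'm/50}\geq n^{c_2nM^{-4q}},
\]
where $c_2>0$ depends only on $\epsilon$. This is a contradiction if $c<c_2/2$. $\square$

\section{Amplification}\label{SecAmplify}

Theorem \ref{Compare} loses a power of $M$, because the relative position sees only points occupied by both tuples. We recover this loss using the randomness of a conjugating permutation. Put $\theta=\epsilon/(16q)$.

\begin{lemma}[Amplification]\label{Amplify}
There are $c,\delta>0$ for which the following holds with high probability. Let $2^{20}\leq M=n/r\leq n^\delta$, $L=\lfloor\sqrt M\rfloor$ and $\Lambda\geq k^{1/2+3\epsilon}$. Let $t$ be even, and suppose $\sigma=t\log k/\log n$ satisfies
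\[
nM^{-5q}\leq\sigma\leq cr/L.
\]
If at most $\Lambda^t$ words of length $t$ join any two given points of $X_r$, then $\|A\|_F\leq k^{2\theta}\Lambda$ for every $F\subset X_{2r}$ with $|F|\leq n^{cL\sigma}$.
\end{lemma}

Put $\mu=15q$ and $\nu=\lceil32(8\mu+1)\sigma\rceil$. Take $c$ small enough that $L\nu\leq r$, and take $\delta$ sufficiently small in terms of $\epsilon$. Assume \eqref{Short} and \eqref{Small}. If $\|A\|_F>k^{2\theta}\Lambda$, then Lemma \ref{Frame} gives two classes and a $D$-core in $F$ with $D=(k^\theta\Lambda)^2$.

\medskip\noindent\textbf{Step 1: Paths with few repetitions.}
Starting at a fixed point of the core, we construct a random path in it with $L$ rounds. Each round is a block of $t/2$ moves of class $1$, followed by one available move of class $2$. The positions of a label just before and just after this last move are its two \textit{contact points} for that round. Let $B_j$ be the set of points that have been contact points in at least $j$ completed rounds, so $B_0=[n]$.

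Choose the moves of a block uniformly among those available, conditioned on the following. Let $x$ be the endpoint of the block, and let $y$ be the identity or any move of class $2$. We require that
\[
|y[x]\cap B_j|\leq2|B_j|/M+\Delta\qquad(0\leq j\leq\mu),
\]
and that $yx$ agrees in at most $\Delta$ labels with each earlier tuple of contact points. Lemma \ref{Equi}, applied to the last $\ell_0$ letters, shows that these conditions hold with probability at least $1/2$. Thus each block has conditional probability at most $2D^{-t/2}$.

The final sets satisfy $|B_{j+1}|\leq2L(2|B_j|/M+\Delta)$. As $4L/M\leq M^{-2/5}$, we get $|B_\mu|\leq nM^{-6q}+4L\Delta$. Call a label \textit{regular} if its $2L$ contact points are distinct and none belongs to $B_\mu$ in the round when it is used. The number of irregular labels is at most
\[
2L(2|B_\mu|/M+\Delta)+4L^2\Delta+L\log^7n\leq L\nu/8.
\]
Each point of $[n]$ is a contact point of at most $2\mu$ regular labels.

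Take two independent such paths. With probability at least $(k^{2L}|F|)^{-1}$, they have the same moves of class $2$ and the same endpoint. Say that a label \textit{splits} in the first round in which its positions after the two blocks differ.

\medskip\noindent\textbf{Step 2: Many labels split.}
Condition on the first path. As long as fewer than $L\nu/2$ labels have split, at least $r+\nu$ remain. If at most $\nu$ of these split in the next round, then after discarding some $\nu$ labels, the block sends a specified $r$-tuple to another specified $r$-tuple. This has conditional probability at most
\[
\binom{2r}{\nu}\Lambda^t\cdot2D^{-t/2}\leq k^{-\theta t/2}.
\]
Here we used $\binom{2r}{\nu}\leq n^{6q\delta\nu}\leq k^{\theta t/4}$. Hence the probability that fewer than $L\nu/2$ labels split altogether is at most $2^Lk^{-\theta tL/4}$.

\medskip\noindent\textbf{Step 3: Many split labels cannot all reunite.}
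We show that, with high probability over the generators, no two such paths have the same moves of class $2$, the same endpoint, and at least $L\nu/2$ split labels. Fix the partition. Write the letters of class $2$ as $g\bar s_ig^{-1}$, where $g$ is uniform and independent of the $\bar s_i$ and of class $1$. Condition on everything except $g$. A label making a move of class $2$ traverses the two edges $(g^{-1}a,a)$ of $g$ indexed by its contact points $a$.

Suppose there are two such paths. At least $L\nu/4$ split labels are regular in both. For one of them, let $(a_i)$ and $(a_i')$ be its sequences of contact points, and let $j$ be the first index at which they differ. This index is odd, since the moves of class $2$ agree.

If $a_j'$ does not occur among the $a_i$, the two full trajectories form a closed walk that uses the edge indexed by $a_j'$ exactly once. Otherwise $a_j'=a_i$ for some $i>j$. Stopping both trajectories at this contact point gives a closed walk that uses the edge indexed by $a_j$ exactly once. In either case, mark that edge.

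Each marked edge is used by at most $4\mu$ of the other labels under consideration. We can therefore select
\[
N=\Big\lceil\frac{L\nu}{4(8\mu+1)}\Big\rceil\geq8L\sigma
\]
labels so that each selected marked edge occurs just once in all the selected closed walks together.

The two sequences of letters can be chosen in at most $k^{2(t+2)L}\leq n^{3L\sigma}$ ways. The starting points of the selected labels can be chosen in $\binom nN$ ways. For each label, there are at most $16L^3$ choices of the two stopping times and the marked occurrence of $g^{\pm1}$.

Fix all these data. Reveal $g$ along each closed walk, in both directions from its starting point, stopping at the marked occurrence. This reveals at most $4LN\leq n/4$ edges. On the event in question, $g$ must also contain $N$ distinct, now specified, unrevealed edges. The conditional probability of this is at most $(2/n)^N$. The total probability is at most
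\[
n^{3L\sigma}(100L^3/N)^N\leq n^{3L\sigma-N/2}\leq n^{-L\sigma}.
\]
This allows a union bound over $r$, $t$ and the partition.

Steps 2 and 3 give $(k^{2L}|F|)^{-1}\leq2^Lk^{-\theta tL/4}$. Thus $|F|\geq n^{\theta L\sigma/5}$, which proves the lemma when $c<\theta/5$. $\square$

\begin{prop}[Long Tuples]\label{LongTuples}
There are $\kappa_0\in(0,1)$ and $\delta_0>0$, depending only on $\epsilon$, for which the following holds with high probability. For $n^{1-\delta_0}\leq r\leq n$ and $t=2\lfloor\kappa_0r\log n/\log k\rfloor$, at most $k^{(1/2+4\epsilon)t}$ words of length $t$ fix any given point of $X_r$.
\end{prop}

For $0\leq j\leq8q-2$, put $a_j=4q-j/2$. We claim that there are $c_j,\delta_j'>0$, depending only on $\epsilon$, such that for powers of two $r$ with $M=n/r\leq n^{\delta_j'}$,
\[
\|A\|_F\leq k^{1/2+3\epsilon+2j\theta}\quad\text{whenever }F\subset X_r,\ |F|\leq n^{c_jnM^{-a_j}}.
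\]
The case $j=0$ is Theorem \ref{Compare}. Suppose the claim holds for some $j<8q-2$. For $M$ bounded in terms of $\epsilon$, the next case follows by decreasing $c_j$.

For larger $M$, choose an even $t$ for which $\sigma$ lies between $c'nM^{-a_j}/2$ and $c'nM^{-a_j}$, where $c'$ is a small constant. The claim applies to balls of radius $t$, and the bounds on $\sigma$ in Lemma \ref{Amplify} hold because $3/2\leq a_j\leq4q$. That lemma gives the next case on $X_{2r}$.

At the last stage $a_j=1$, so the bound $k^{1/2+4\epsilon}$ holds for sets of size at most $n^{cr}$. Apply it to balls. For general $r$, keep only the first $r'$ labels, where $r'$ is a power of two in $(r/2,r]$. $\square$

\section{Cutoff for Random Shuffles}\label{SecEnd}

We now prove Theorem \ref{Main}. Representations with $1<d_\rho\leq n^{12/\epsilon}$ are covered by \eqref{Small}. For the rest, put
\[
\delta=\min(\delta_0,\epsilon\kappa_0/2),\qquad r=\Big\lfloor\frac{\epsilon\log d_\rho}{6\log n}\Big\rfloor.
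\]
Then $2\leq r\leq n$ and $d_\rho\geq n^{6r/\epsilon}$. We verify \eqref{Trace} with $\Lambda=k^{1/2+5\epsilon}$.

\medskip\noindent\textbf{Case 1: $r\leq n^{1-\delta}$.}
Take $\kappa$ and $t$ from Proposition \ref{ShortTuples}, so $n^{\kappa r}\leq k^t\leq n^{2\kappa r}$. The number of words of length $t$ with at least $n^{1-\epsilon\kappa}$ fixed points is at most
\[
2n^{\epsilon\kappa r}k^{(1/2+\epsilon)t}\leq2k^{(1/2+2\epsilon)t}.
\]
By \eqref{LS}, every other word has $|\chi(w)|/d_\rho\leq d_\rho^{-\epsilon\kappa/3}\leq k^{-t}$.

\medskip\noindent\textbf{Case 2: $r>n^{1-\delta}$.}
Take $t$ from Proposition \ref{LongTuples}. The number of words of length $t$ with at least $r$ fixed points is at most
\[
\binom nrk^{(1/2+4\epsilon)t}\leq(en^\delta)^rk^{(1/2+4\epsilon)t}\leq k^{(1/2+5\epsilon)t}.
\]
By \eqref{LS2}, every other word has $|\chi(w)|/d_\rho\leq d_\rho^{-1/6}\leq k^{-t}$.

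\medskip
In both cases \eqref{Trace} holds with $t\geq c\log d_\rho/\log k$. Lemma \ref{Outliers} gives $\|\rho(A)\|\leq k^{1/2+6\epsilon}$ for all these representations, proving Theorem \ref{Main}. $\square$

To prove Corollary \ref{Cutoff}, note that after $t$ steps the walk has at most $k^t$ possible positions. This gives the lower bound. Every nontrivial irreducible representation of the alternating group occurs in an irreducible representation of $S_n$ of dimension greater than $1$. By Theorem \ref{Main} and Cauchy--Schwarz, the total variation distance at time $t$ is at most $\sqrt{n!}\,k^{-(1/2-\epsilon)t}$. This gives the upper bound.

Finally, choose $\epsilon_k\to0$ so that Theorem \ref{Main} applies to each large $k$ with $\epsilon=\epsilon_k$. Choose an increasing sequence $n_k\geq k$ such that its failure probability is at most $1/k$ for $n\geq n_k$. Then $k^*(n)=\max\{k:n_k\leq n\}$ has the required property. $\square$

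We conjecture that $k^{1/2+\epsilon}$ can be replaced by $2\sqrt{k-1}+o(1)$ for every fixed $k\geq3$. By the theorem of Lubetzky and Peres \cite{LP}, this would give exact cutoff at each such degree. Our argument loses powers of $\log k$ in passing from eigenvalues to cores and in removing outliers, and it does not reach this bound.

\begin{thebibliography}{99}
\bibitem{BL} Y. Bilu and N. Linial, Lifts, discrepancy and nearly optimal spectral gap, Combinatorica 26 (2006).
\bibitem{BC} C. Bordenave and B. Collins, Eigenvalues of random lifts and polynomials of random permutation matrices, Ann. of Math. 190 (2019).
\bibitem{BGGT} E. Breuillard, B. Green, R. Guralnick and T. Tao, Expansion in finite simple groups of Lie type, J. Eur. Math. Soc. 17 (2015).
\bibitem{BS} A. Broder and E. Shamir, On the second eigenvalue of random regular graphs, FOCS (1987).
\bibitem{Cas} E. Cassidy, Random permutations acting on $k$-tuples have near-optimal spectral gap for $k=\mathrm{poly}(n)$, arXiv:2412.13941.
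\bibitem{CGTV} C.-F. Chen, J. Garza-Vargas, J. Tropp and R. van Handel, A new approach to strong convergence, arXiv:2405.16026.
\bibitem{DW} P. Diaconis and P. M. Wood, Random doubly stochastic tridiagonal matrices, Random Structures Algorithms 42 (2013).
\bibitem{DLP} J. Ding, E. Lubetzky and Y. Peres, Total variation cutoff in birth-and-death chains, Probab. Theory Related Fields 146 (2010).
\bibitem{DH} C. Dou and M. Hildebrand, Enumeration and random random walks on finite groups, Ann. Probab. 24 (1996).
\bibitem{Eb} S. Eberhard, The trivial lower bound for the girth of $S_n$, arXiv:1706.09972.
\bibitem{EJ} S. Eberhard and U. Jezernik, Babai's conjecture for high-rank classical groups with random generators, Invent. Math. 227 (2022).
\bibitem{FJRST} J. Friedman, A. Joux, Y. Roichman, J. Stern and J.-P. Tillich, The action of a few permutations on $r$-tuples is quickly transitive, Random Structures Algorithms 12 (1998).
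\bibitem{HSZ} H. Helfgott, \'A. Seress and A. Zuk, Random generators of the symmetric group: diameter, mixing time and spectral gap, J. Algebra 421 (2015).
\bibitem{HO} J. Hermon and S. Olesker-Taylor, Cutoff for almost all random walks on Abelian groups, arXiv:2102.02809.
\bibitem{JMRW} F. Jeronimo, T. Mittal, S. Roy and A. Wigderson, Almost Ramanujan expanders from arbitrary expanders via operator amplification, FOCS (2022).
\bibitem{Kas} M. Kassabov, Symmetric groups and expander graphs, Invent. Math. 170 (2007).
\bibitem{LaS} M. Larsen and A. Shalev, Characters of symmetric groups: sharp bounds and applications, Invent. Math. 174 (2008).
\bibitem{LiS} M. Liebeck and A. Shalev, Fuchsian groups, coverings of Riemann surfaces, subgroup growth, random quotients and random walks, J. Algebra 276 (2004).
\bibitem{LP} E. Lubetzky and Y. Peres, Cutoff on all Ramanujan graphs, Geom. Funct. Anal. 26 (2016).
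\bibitem{SX} P. Sarnak and X. Xue, Bounds for multiplicities of automorphic representations, Duke Math. J. 64 (1991).
\bibitem{Smith} A. Smith, The cutoff phenomenon for random birth and death chains, arXiv:1212.5614.
\bibitem{Wil} D. B. Wilson, Random random walks on $\mathbb Z_2^d$, Probab. Theory Related Fields 108 (1997).
\bibitem{Zhu} H. Zhu, Cutoff for random Cayley graphs of finite groups, arXiv:2610.41347.
\end{thebibliography}

\end{document}
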